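# Sharp energy-space stability of periodic Camassa–Holm waves under subharmonic and localized perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth periodic traveling wave of the Camassa–Holm equation is nonlinearly stable in $H^1$ up to a phase modulation. This holds on the line and on every multiple of the period, with constants independent of the domain. No sign condition is imposed on the momentum, and the estimate persists through wave breaking. We deduce spectral stability on the line, and orbital stability on $n$ periods with a Lipschitz constant of the optimal order $n$. The proof rests on an exact conservation law whose density is a sum of squares. We also prove the monotonicity criterion that Geyer, Martins, Natali and Pelinovsky left open.

## 1. Introduction

We write the Camassa–Holm equation [4] as
$$u_t+uu_x+G'*\big(u^2+\tfrac12u_x^2\big)=0,\qquad G(x)=\tfrac12e^{-|x|}. \tag{1.1}$$
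Its smooth periodic traveling waves $\phi(x-ct)$ with $c>0$ are the nonconstant periodic solutions of
$$\phi'^2=R(\phi),\qquad R(z)=z^2+2b-\frac{2a}{c-z},\qquad \mu:=\phi-\phi''=\frac a{(c-\phi)^2}. \tag{1.2}$$

We use the following facts from [9, Section 2]. The waves exist for $0<a<4c^3/27$ and $b_-(a)<b<b_+(a)$. They satisfy $0<\phi<c$, depend smoothly on the parameters, and shrink to constants on the curve $b=b_-(a)$. The minimal period $\mathfrak L(a,b)$ is strictly increasing in $b$. For fixed $c$ and $L$, the waves of minimal period $L$ form a $C^1$ family $b=\mathcal B_L(a)$, $0<a<a_L$, where $\mathfrak L(a_L,b)\to L$ as $b\downarrow b_-(a_L)$. Along this family put
$$M=\int_0^L\phi\,dx,\qquad E=\frac12\int_0^L(\phi^2+\phi'^2)\,dx .$$

### Previous results

- Lenells [13] used integrability to prove orbital stability in the $H^1$ norm on a fixed torus, for $H^3$ data with $u_0-u_0''>0$.
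- Geyer, Martins, Natali and Pelinovsky [9] obtained spectral and orbital stability under perturbations of the same period, provided that $a\mapsto E/M^2$ is strictly decreasing. They checked this condition numerically and left its proof open. Their result is unconditional for $b\le0$ and for small amplitude.
- Ehrman and Johnson [8] gave a criterion for co-periodic orbital stability in $H^3$ for the $b$-family of equations.
- For localized perturbations, Johnson and Oregero [12] proved that the spectrum is imaginary near the origin. They assume a nondegeneracy condition and strict hyperbolicity of the Whitham system, which is hyperbolic by Abenda and Grava [1].
- For the KdV equation, Bukieda and de Rijk [3] recently proved nonlinear stability of cnoidal waves up to a phase modulation, for localized $H^3$ perturbations that are small in $H^2$.

For (1.1) I know of no earlier nonlinear result for localized perturbations of periodic waves, no estimate uniform in the number of periods, and no proof of spectral stability on the line for all waves.

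### New results

The first theorem removes the hypothesis from the main theorem of [9].

**Theorem 1.** *For all $c>0$, $L>0$ and $a\in(0,a_L)$, we have $\dfrac{d}{da}\dfrac{E}{M^2}<0$.*

Now fix any wave $\phi$, with minimal period $L$. Let $\mathbb X$ be $\mathbb R$ or $\mathbb T_n=\mathbb R/nL\mathbb Z$, $n\ge1$. **The positive constants $C$ and $\delta$ depend only on $\phi$, never on $\mathbb X$, on time, or on the data.**

An $H^1$-small perturbation may have an arbitrarily steep negative slope, which leads to wave breaking [5]. We therefore use conservative weak solutions [2, 11], constructed for our data in Section 3. They coincide with strong solutions as long as those exist. They carry a measure $\nu_s(t)\ge0$, zero for almost every $t$, that records the energy concentrated by breaking.

As in [3], we measure distance up to a modulation of the phase. For $u,\gamma\in H^1_{\rm loc}(\mathbb X)$ set $\phi_\gamma(x)=\phi(x+\gamma(x))$ and
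$$\rho[u,\gamma]=(u-\phi_\gamma)^2+\big((u-\phi_\gamma)'\big)^2+\gamma'^2,\qquad \operatorname{dist}(u)^2=\inf_\gamma\int_{\mathbb X}\rho[u,\gamma]\,dx .$$
This quantity is translation invariant, and $\operatorname{dist}(u)\le\|u-\phi\|_{H^1(\mathbb X)}$.

**Theorem 2 (main theorem).** *There are $\delta$ and $C$ with the following property. Let $u_0,\gamma_0\in H^1_{\rm loc}(\mathbb X)$, and suppose that $\rho_0=\rho[u_0,\gamma_0]$ satisfies*
$$\varepsilon^2:=\int_{\mathbb X}\rho_0\,dx<\infty,\qquad \sup_x\int_x^{x+L}\rho_0\le\delta^2 .$$
*Then the conservative solution with data $u_0$ is global, and*
$$\operatorname{dist}(u(t))^2+\nu_s(t)(\mathbb X)\le C\varepsilon^2\qquad\text{for all }t\in\mathbb R .$$

Taking $\gamma_0=0$ covers all data with $\varepsilon=\|u_0-\phi\|_{H^1(\mathbb X)}\le\delta$. In general only smallness on each period is required. The total size $\varepsilon$ may be large, and on the line $\gamma_0$ may be unbounded.

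The linearization about $\phi$ in the moving frame is $V_t=AV$, where
$$A=\partial_x(1-\partial_x^2)^{-1}\big[-\partial_x(c-\phi)\partial_x+c-3\phi+\phi''\big].$$

**Theorem 3.**

*(a) For every $n$ and every $u_0\in H^1(\mathbb T_n)$,*
$$\sup_t\inf_{x_0}\|u(t)-\phi(\cdot+x_0)\|_{H^1(\mathbb T_n)}\le Cn\,\|u_0-\phi\|_{H^1(\mathbb T_n)} .$$

*(b) If $\varepsilon=\|u_0-\phi\|_{H^1(\mathbb X)}\le\delta$, then for all $t$ and all bounded intervals $I\subset\mathbb X$,*
$$\inf_{x_0}\|u(t)-\phi(\cdot+x_0)\|_{H^1(I)}\le C(1+|I|)\varepsilon,\qquad \|u(t)-\phi(\cdot-ct)\|_{H^1(\mathbb X)}\le C(1+|t|)\varepsilon .$$

*(c) We have $\|e^{tA}\|\le C(1+|t|)$ on $L^2(\mathbb X)$ and on $H^1(\mathbb X)$. In particular, the spectrum of $A$ on $L^2(\mathbb R)$ and on every $L^2(\mathbb T_n)$ lies in $i\mathbb R$.*

*(d) The factor $n$ in (a) cannot be replaced by $o(n)$. The factors $1+|t|$ in (b) and (c) cannot be replaced by $o(|t|)$. This remains true for smooth and arbitrarily small perturbations.*

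### Method

We construct a phase $\psi(x,t)$ for which
$$\int\Big[(u-\phi(\psi))^2+\frac{c-\phi(\psi)}{\sigma}\,(u_x-\phi'(\psi))^2\Big]dx \tag{1.3}$$
is exactly conserved, for a suitable constant $\sigma>0$. The phase is a reparametrization of the Riccati variable $2\sigma f_x/f-u_x$. Here $f$ solves the Lax pair of [4], with spectral parameter $1/(2\sigma)$ in the spectral gap of the wave.

The use of Floquet data for the stability of (1.1) goes back to [13], and the periodic Lax operator at $H^1$ regularity is studied in [7]. For KdV, Deconinck and Kapitula [6] tuned a free parameter in a conserved functional to make its Hessian semidefinite on all multiples of the period. Our functional (1.3) is itself nonnegative, so no analysis of a Hessian is needed.

## 2. The profile, and proof of Theorem 1

The numbers $e_1=\min\phi$ and $e_2=\max\phi$ are simple zeros of $R$, and $R>0$ between them. The cubic $(c-z)R(z)$ has leading terms $-z^3+cz^2$ and equals $-2a$ at $z=c$. Hence, for some $e_0<e_1$,
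$$R(z)=\frac{(z-e_0)(z-e_1)(e_2-z)}{c-z},\qquad e_0+e_1+e_2=c,\qquad \prod_j(c-e_j)=2a. \tag{2.1}$$

For any $s<c$, put $\sigma=c-s$ and $g=\phi-s$. Then
$$g'^2-2gg''+(1-2\mu/\sigma)g^2=R(s). \tag{2.2}$$
To check this, insert (1.2). The terms without $a$ give $(\phi-g)^2+2b=s^2+2b$. Since $c-\phi=\sigma-g$, the remaining terms give $-2a/\sigma$.

**Proof of Theorem 1.** Take the waves even, with $\phi(0)=e_2$ and $\phi(L/2)=e_1$. For $j=0,1,2$ put $\sigma_j=c-e_j$ and $f_j=|\phi-e_j|^{1/2}$. By (2.2) with $s=e_j$,
$$4f_j''=(1-2\mu/\sigma_j)f_j\quad\text{on }[0,L/2].$$
We have $f_1(L/2)=0$ and $f_2(0)=0$, and in all other cases $f_j'$ vanishes at the endpoints. These boundary conditions do not depend on $a$. For two parameter values $a$ and $\tilde a$, Green's identity therefore gives
$$\int_0^{L/2}\big(\mu/\sigma_j-\tilde\mu/\tilde\sigma_j\big)f_j\tilde f_j\,dx=0 .$$
Dividing by $a-\tilde a$ and letting $\tilde a\to a$, we get $\int_0^L(\phi-e_j)\,\partial_a(\mu/\sigma_j)\,dx=0$.

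Write a dot for $d/da$. Since $\int\mu=M$, $\int\phi\mu=2E$ and $\int\phi\dot\mu=\dot E$, this says
$$\dot E-e_j\dot M=(2E-e_jM)\,\dot\sigma_j/\sigma_j. \tag{2.3}$$
Here $2E-e_jM=\int(\phi-e_j)\mu\ne0$, because $\mu>0$ and $\phi-e_j$ has one sign.

Suppose that the derivative of $E/M^2$ vanishes at some $a$. Then $\dot E=2E\dot M/M$, so (2.3) gives $\dot\sigma_j=\sigma_j\dot M/M$ for each $j$. As $\sum_j\sigma_j=2c$ is constant, $\dot M=0$, and thus every $\dot\sigma_j=0$. This contradicts $\sigma_0\sigma_1\sigma_2=2a$. So the derivative has a constant nonzero sign on $(0,a_L)$.

It remains to find the sign. For any $b'\in(b_-(a_L),b_+(a_L))$ and $a$ near $a_L$, we have $\mathfrak L(a,b')>L$, and hence $b_-(a)<\mathcal B_L(a)<b'$. Thus $\phi$ tends in $C^1$ to a positive constant as $a\uparrow a_L$, and $E/M^2\to1/(2L)$. By Cauchy–Schwarz, $E/M^2>1/(2L)$ for $a<a_L$. The sign is therefore negative. ∎

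## 3. Conservative solutions

We use the Lagrangian variables of [10, 11], in a space that allows a periodic background. Functions on $\mathbb T_n$ are regarded as periodic functions on $\mathbb R$.

Let $\sup_x\|u_0\|_{H^1(x,x+1)}<\infty$. Define
$$y_0(\xi)+\int_0^{y_0(\xi)}u_0'^2\,dx=\xi,\qquad U_0=u_0\circ y_0,\qquad h_0=1-y_0'=u_0'(y_0)^2y_0' .$$
Then $y_0$ and $U_0$ are Lipschitz. Writing $q=y_\xi$ and $r=U_\xi$, we solve
$$y_t=U,\qquad U_t=-Q,\qquad h_t=2(U^2-P)r, \tag{3.1}$$
where $P=I_++I_-$, $Q=I_+-I_-$, and
$$I_\pm(\xi)=\frac14\int_{\pm(\eta-\xi)>0}e^{\mp(y(\eta)-y(\xi))}(2U^2q+h)(\eta)\,d\eta .$$
Differentiation gives
$$P_\xi=Qq,\qquad Q_\xi=(P-U^2)q-h/2. \tag{3.2}$$

**Local existence.** For some $\kappa>0$ we have $y_0(\eta)-y_0(\xi)\ge\kappa(\eta-\xi)-1$ whenever $\eta>\xi$. So the kernels decay exponentially when $y-y_0$ is bounded. Together with (3.2), this shows that (3.1) is an ODE for
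$$(y-y_0,U,h)\in W^{1,\infty}\times W^{1,\infty}\times L^\infty$$
whose right side is Lipschitz on bounded sets. It has a unique maximal solution. For almost every $\xi$,
$$q_t=r,\qquad r_t=h/2+(U^2-P)q,\qquad h_t=2(U^2-P)r. \tag{3.3}$$
This linear system preserves $qh-r^2=0$, and initially $q+h=1$. Consequently
$$q,h\ge0,\qquad qh=r^2, \tag{3.4}$$
and $q+h$ is bounded away from zero on compact time intervals.

**Continuation.** By (3.4), we have $|Q|\le P$ and
$$U(\xi)^2=\int_{-\infty}^\xi e^{y(\eta)-y(\xi)}(U^2q+2Ur)\,d\eta\le4P(\xi).$$
By (3.3) and Gronwall's inequality, *the solution continues as long as $\|P\|_\infty$ stays bounded.*

**Eulerian variables.** The map $y(\cdot,t)$ is nondecreasing and onto, and it pushes $q\,d\xi$ forward to $dx$. By (3.4), the formula $u(y(\xi,t),t)=U(\xi,t)$ defines $u(t)\in H^1_{\rm loc}$, with $r=u_x(y)q$ and $h=u_x(y)^2q$ almost everywhere on $\{q>0\}$. Let $\nu_s(t)$ be the push-forward $y_\#(h1_{\{q=0\}}d\xi)$.

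The zeros of $q(\xi,\cdot)$ are isolated, since $q_{tt}=h/2>0$ there. By Fubini's theorem, for almost every $t$ we have $q>0$ almost everywhere. At those times $\nu_s=0$, and $Q$ equals $G'*(u^2+u_x^2/2)$ evaluated at $y$. For a test function $\chi$,
$$\frac d{dt}\int u\chi\,dx=\frac d{dt}\int U\chi(y)q\,d\xi=\int\big(\tfrac12U^2\chi'(y)-Q\chi(y)\big)q\,d\xi .$$
So $u$ is a weak solution of (1.1). This is the *conservative solution*.

If a solution of (1.1) has $u$ and $u_x$ bounded and continuous, its characteristics give a solution of (3.1) with $h=r^2/q$. By uniqueness it is the conservative solution. This applies to the $H^s$ solutions, $s>3/2$, considered in [9].

**The periodic case.** On $\mathbb T_n$ put $\Xi=nL+\int_0^{nL}u_0'^2$. By uniqueness, $U$ and $h$ are $\Xi$-periodic and $y(\xi+\Xi)=y(\xi)+nL$. Since $(U^2q+h)_t=(U^3-2UP)_\xi$, the integral of $U^2q+h$ over a period is constant. Hence $P$ stays bounded, the solution is global, and
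$$\|u(t)\|_{H^1(\mathbb T_n)}\le\|u_0\|_{H^1(\mathbb T_n)}. \tag{3.5}$$

## 4. The conservation law

By (2.1), $c-2e_1=e_2-(e_1-e_0)<e_2$. We may therefore fix $s$ with
$$\max(e_1,\,c-2e_1)<s<e_2 .$$
Put $\sigma=c-s$, $g=\phi-s$ and $W=-\sqrt{R(s)}<0$. Define the $L$-periodic functions
$$Y=\sigma\frac{\phi'+W}{g},\qquad \Omega=Y-\phi',\qquad N=Y^2+\sigma(2\phi-\sigma),$$
$$\alpha=\frac1N,\qquad \beta=\frac YN,\qquad \bar P=c\phi-\tfrac12\phi^2-b .$$

The function $g$ has two simple zeros per period. At one of them $\phi'=-W$, and $Y$ is smooth there. At the other $\phi'=W$, and $1/Y$ is smooth with a simple zero. We call the latter points poles. Our choice of $s$ gives $2\phi-\sigma>0$. Hence *$\alpha\ge0$ and $\beta$ extend to smooth periodic functions on $\mathbb R$.*

**Lemma 4.** *Away from the poles,*
$$2\sigma\Omega'=-N, \tag{4.1}$$
$$gY^2/\sigma-2Y\phi'+\phi'^2=\phi^2+2b-\sigma(\phi+s), \tag{4.2}$$
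$$2(\phi-c)\Omega'=\Omega^2-\sigma^2+2\sigma\phi+2(\bar P-\phi^2). \tag{4.3}$$

*Proof.* By (2.2),
$$2\sigma Y'+Y^2=\sigma^2(2gg''-g'^2+W^2)/g^2=\sigma^2-2\sigma\mu,$$
which is (4.1). Next,
$$gY^2/\sigma-2Y\phi'=Y(W-\phi')=\sigma\frac{R(s)-R(\phi)}{g}=-\sigma(\phi+s)+\frac{2a}{c-\phi}.$$
Adding $\phi'^2=R(\phi)$ gives (4.2). Finally, by (4.1) and (4.2),
$$2(\phi-c)\Omega'=(1-g/\sigma)N=\Omega^2-\phi^2-2b+\sigma(\phi+s)+(c-\phi)(2\phi-\sigma),$$
which is (4.3). ∎

In the rest of this section, the profile functions $\phi,\phi',g,Y,\Omega,N,\alpha,\beta,\bar P$ are evaluated at a new variable $\psi$. Define
$$v=U-\phi,\qquad p=r-\phi'q,\qquad \Pi=h-2\phi'r+\phi'^2q,$$
and
$$\begin{aligned}
\mathcal S&=q+2\sigma\alpha vq+2\beta p+\alpha\Pi, &\qquad \mathcal T&=\phi-c-2\sigma\alpha\big(\sigma v+P-\bar P-U^2+\phi^2\big),\\
D&=v^2q+\frac{c-\phi}{\sigma}\,\Pi, & J&=(U+s)v^2-2v(P-\bar P).
\end{aligned}$$

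**Proposition 5.** *Take a solution from Section 3, and a Lipschitz function $\psi(\cdot,0)$ with $\psi_\xi=\mathcal S$ at $t=0$. Extend it by solving $\psi_t=\mathcal T$ for each $\xi$. Then, throughout the interval of existence,*
$$\psi_\xi=\mathcal S,\qquad D_t=J_\xi .$$

*Proof.* First regard $\psi,U,P,Q,q,r,h$ as independent variables. Introduce the vector fields
$$\mathbf d_t=\mathcal T\partial_\psi-Q\partial_U+r\partial_q+\big(\tfrac h2+(U^2-P)q\big)\partial_r+2(U^2-P)r\,\partial_h,$$
$$\mathbf d_\xi=\mathcal S\partial_\psi+r\partial_U+Qq\,\partial_P .$$
We apply $\mathbf d_t$ only to functions of $(\psi,U,q,r,h)$, and $\mathbf d_\xi$ only to functions of $(\psi,U,P)$. We claim that
$$\mathbf d_t\mathcal S=\mathbf d_\xi\mathcal T,\qquad \mathbf d_tD=\mathbf d_\xi J. \tag{4.4}$$
All four expressions are smooth in the independent variables. It therefore suffices to prove (4.4) when $\psi$ is not a pole.

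*Step 1: the first identity.* Set
$$S=\mathbf d_\xi\Omega=\Omega'\mathcal S,\qquad T=\mathbf d_t\Omega=\Omega'\mathcal T,\qquad B=\Omega^2-\sigma^2+2\sigma U .$$
By (4.1) and (4.3),
$$-2\sigma S=Nq+2\sigma vq+2Yp+\Pi=Bq+2\Omega r+h,\qquad T=\tfrac12B+P-U^2. \tag{4.5}$$
Therefore
$$\begin{aligned}
-2\sigma\,\mathbf d_tS&=2(T+U^2-P)(\Omega q+r)+Br+\Omega h-2\sigma Qq\\
&=\Omega(Bq+2\Omega r+h)+2(B-\Omega^2)r-2\sigma Qq\\
&=-2\sigma\big[\Omega S+(\sigma-2U)r+Qq\big]=-2\sigma\,\mathbf d_\xi T .
\end{aligned}$$
Since $\mathbf d_tS-\mathbf d_\xi T=\Omega'(\mathbf d_t\mathcal S-\mathbf d_\xi\mathcal T)$ and $\Omega'\ne0$, the first identity follows.

*Step 2: decomposition of $D$.* We have
$$D=(U^2q+h)-2sUq+2(\sigma s-b)q+2W(\Omega q+r)+2gS. \tag{4.6}$$
To verify this, substitute $U=\phi+v$, $h=\Pi+2\phi'p+\phi'^2q$, $\Omega q+r=Yq+p$ and the first expression in (4.5). On the right side:

- the coefficient of $v^2q$ is $1$;
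- the coefficient of $\Pi$ is $1-g/\sigma=(c-\phi)/\sigma$;
- the coefficient of $vq$ is $2(\phi-s-g)=0$;
- the coefficient of $p$ is $2(\phi'+W-gY/\sigma)=0$.

What remains is $q$ times
$$\phi^2-2s\phi+2(\sigma s-b)-g(2\phi-\sigma)+\big[\phi'^2+2WY-gY^2/\sigma\big].$$
Since $W=gY/\sigma-\phi'$, the bracket is the left side of (4.2). By (4.2), the whole expression vanishes.

*Step 3: the flux.* Each term of (4.6) is a conserved density:
$$\mathbf d_t(U^2q+h)=\mathbf d_\xi(U^3-2UP),\qquad \mathbf d_t(Uq)=\mathbf d_\xi(\tfrac12U^2-P),\qquad \mathbf d_tq=\mathbf d_\xi U,$$
$$\mathbf d_t(\Omega q+r)=\tfrac12(Bq+2\Omega r+h)=-\sigma\,\mathbf d_\xi\Omega,\qquad \mathbf d_t(gS)=\mathbf d_\xi(gT).$$
The last formula uses Step 1. Thus $\mathbf d_tD=\mathbf d_\xi J_*$, where
$$J_*=U^3-(2\phi-s)U^2+2(\sigma\phi-b)U-2vP+g(\Omega^2-\sigma^2)-2\sigma W\Omega .$$
Expanding $U=\phi+v$ gives $J_*=J+\Theta(\psi)$, with
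$$\Theta=-\phi^3+(s+2\sigma)\phi^2-2b\phi+g(\Omega^2-\sigma^2)-2\sigma W\Omega .$$
Using $g\Omega-\sigma W=(c-\phi)\phi'$ and (4.3), we find
$$\Theta'=\phi'\big[\Omega^2-\sigma^2+2\sigma\phi+2(\bar P-\phi^2)+2(c-\phi)\Omega'\big]=0 .$$
This proves (4.4).

*Step 4: application to the solution.* The function $\mathcal T$ is smooth and periodic in $\psi$, and $U,P$ are continuous in time with values in $W^{1,\infty}$. Hence $\psi$ exists as long as the solution does, and $\psi-\psi(\cdot,0)$ is $C^1$ in time with values in $W^{1,\infty}$. By (3.1)–(3.3) and the first identity in (4.4),
$$(\psi_\xi-\mathcal S)_t=(\partial_\psi\mathcal T)\,(\psi_\xi-\mathcal S).$$
So $\psi_\xi=\mathcal S$ at all times. The fields $\mathbf d_t$ and $\mathbf d_\xi$ now compute the actual derivatives of $D$ and $J$, and $D_t=J_\xi$. ∎

By (3.4), we have $\Pi\ge0$, $p^2=q\Pi$ and $h\le2\Pi+Cq$. Hence
$$D\ge0,\qquad v^2q+\Pi\le CD,\qquad U^2q+h\le C(q+D). \tag{4.7}$$
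Let $\mathcal D(t)=\int D\,d\xi$, where the integral is over $\mathbb R$ if $\mathbb X=\mathbb R$ and over $[0,\Xi]$ if $\mathbb X=\mathbb T_n$. This is (1.3) in Lagrangian form.

**Corollary 6.** *In Proposition 5, assume that $\mathcal D(0)<\infty$. On $\mathbb T_n$, assume also that $\psi(\xi+\Xi,0)=\psi(\xi,0)+nL$. Then the solution is global, and $\mathcal D(t)=\mathcal D(0)$ for all $t$.*

*Proof.* We have
$$\int_{\xi_1}^{\xi_2}\big(D(\xi,t)-D(\xi,0)\big)\,d\xi=\int_0^t\big(J(\xi_2,t')-J(\xi_1,t')\big)\,dt'. \tag{4.8}$$
On $\mathbb T_n$ the relation $\psi(\xi+\Xi)=\psi(\xi)+nL$ persists by uniqueness. So $J$ is periodic and $\mathcal D$ is constant.

On $\mathbb R$, fix a compact time interval. There $J$ is bounded, so (4.8) and $D\ge0$ give $\mathcal D(t)<\infty$. Since $v$ is bounded and $q+\Pi$ is bounded away from zero, $v^2$ is at most a constant multiple of $D$. Thus $v(\cdot,t)$ is square integrable and Lipschitz, so it tends to zero at infinity. The same then holds for $J$. Dominated convergence in (4.8) shows that $\mathcal D$ is constant.

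In both cases (4.7) gives
$$P(\xi)\le C\int_{\mathbb R}e^{-|y(\xi)-y(\eta)|}(q+D)\,d\eta\le C(1+\mathcal D(0)).$$
On $\mathbb T_n$, the last step sums a geometric series over periods. The solution is therefore global. ∎

## 5. Proof of Theorem 2

We need an initial phase with $\mathcal D(0)\le C\varepsilon^2$. In Eulerian variables, the constraint $\psi_\xi=\mathcal S$ at $t=0$ reads
$$\psi_0'=1+2\sigma\alpha(\psi_0)\big(u_0-\phi(\psi_0)\big)+2\beta(\psi_0)\big(u_0'-\phi'(\psi_0)\big)+\alpha(\psi_0)\big(u_0'-\phi'(\psi_0)\big)^2. \tag{5.1}$$
For $u_0=\phi$ it has the solution $\psi_0=x$. The linearization at this solution is $\zeta'=-k\zeta$, where
$$k=2\sigma\alpha\phi'+2\beta\phi''.$$

**Lemma 7.** *The mean $\bar k$ of $k$ over a period is positive.*

*Proof.* Differentiate the definition of $N$ and use $Y'=\phi''-N/(2\sigma)$. Away from the zeros of $g$, this gives
$$k=\frac{N'}N+\frac Y\sigma=\big(\log(N|g|)\big)'+\frac Wg .$$
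Near a zero $x_*$ of $g$, the function $N|g|$ is asymptotic to a positive multiple of $|x-x_*|^{\pm1}$. So the principal value of the first term over a period is zero. By (2.1),
$$\int_0^Lk\,dx=2W\ {\rm p.v.}\!\int_{e_1}^{e_2}\frac{\omega(z)\,dz}{(z-s)\sqrt{(z-e_1)(e_2-z)}},\qquad \omega(z)=\sqrt{\frac{c-z}{z-e_0}} .$$
We use the classical formula ${\rm p.v.}\int_{-1}^1(z-z_0)^{-1}(1-z^2)^{-1/2}dz=0$ for $|z_0|<1$. It allows us to replace $\omega(z)$ by $\omega(z)-\omega(s)$. Since $\omega$ is strictly decreasing, the integral is negative. As $W<0$, the lemma follows. ∎

**Lemma 8.** *Under the hypotheses of Theorem 2, with $\delta$ small, (5.1) has a locally absolutely continuous solution such that $\psi_0-x$ is a function on $\mathbb X$ and*
$$\int_{\mathbb X}\big[(u_0-\phi(\psi_0))^2+(u_0'-\phi'(\psi_0))^2\big]dx\le C\varepsilon^2 .$$

*Proof.* Put $\theta=x+\gamma_0$, $v_0=u_0-\phi(\theta)$ and $p_0=u_0'-\phi'(\theta)$. Then $v_0^2+p_0^2+\gamma_0'^2\le C\rho_0$.

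We seek $\psi_0=\theta+\zeta$. The right side of (5.1) is a linear combination of $1,v_0,p_0,p_0^2$, with coefficients that are smooth and periodic in $\theta$ and $\zeta$. The coefficient of $1$ is $1-k(\theta)\zeta+O(\zeta^2)$. So (5.1) takes the form
$$\zeta'+k(\theta)\theta'\zeta=Z(x,\zeta).$$
With $m=\sqrt{\rho_0}+\rho_0$, we have for $|\zeta|\le1$
$$|Z|\le C(m+\zeta^2),\qquad |\partial_\zeta Z|\le C(m+|\zeta|).$$
It suffices to find a fixed point of
$$(\Gamma\zeta)(x)=\int_{-\infty}^x\exp\Big(-\int_{\theta(x')}^{\theta(x)}k\Big)Z(x',\zeta(x'))\,dx' .$$

Local smallness gives $|\gamma_0(x)-\gamma_0(x')|\le C\delta(1+|x-x'|)$. By Lemma 7, for small $\delta$ the kernel is at most $K(x-x')$, where $K(x)=Ce^{-\bar kx/2}1_{x>0}$. Moreover,
$$\|K*m\|_\infty\le C\delta,\qquad \|K*m\|_{L^2(\mathbb X)}\le C\varepsilon .$$
The second bound follows from Young's inequality and
$$\|K*\rho_0\|_{L^2}^2\le\|K*\rho_0\|_\infty\|K*\rho_0\|_{L^1}\le C\delta^2\varepsilon^2 .$$

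Thus, for a suitable $C_1$ and small $\delta$, the map $\Gamma$ is a contraction of the ball $\|\zeta\|_\infty\le C_1\delta$ in $L^\infty(\mathbb X)$. On this ball,
$$\|\Gamma\zeta\|_{L^2}\le C\varepsilon+\tfrac12\|\zeta\|_{L^2}.$$
Iterating from $\zeta=0$ and applying Fatou's lemma, we see that the fixed point satisfies $\|\zeta\|_{L^2}\le C\varepsilon$. The integrand in the statement is at most $C(\rho_0+\zeta^2)$, which finishes the proof. ∎

**Proof of Theorem 2.** Put $\psi(\xi,0)=\psi_0(y_0(\xi))$. By (5.1) and the chain rule, $\psi_\xi=\mathcal S$ at $t=0$. In particular $\psi(\cdot,0)$ is Lipschitz. Lemma 8 and Corollary 6 show that the solution is global and that
$$\mathcal D(t)=\mathcal D(0)\le C\varepsilon^2 .$$

Fix $t$. It remains to turn $\psi$ into an $H^1_{\rm loc}$ modulation. Let $\xi(x)=\max\{\xi:y(\xi,t)=x\}$, and set
$$\tilde\psi(x)=\psi(\xi(x),t),\qquad \tilde v=u-\phi(\tilde\psi),\qquad \tilde p=u_x-\phi'(\tilde\psi).$$
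Almost everywhere on $\{q>0\}$ we have $v=\tilde v(y)$, $p=\tilde p(y)q$ and $\Pi=\tilde p(y)^2q$. On $\{q=0\}$ we have $p=0$ and $\Pi=h$. Hence (4.7) yields
$$\|\tilde v\|_{L^2}^2+\|\tilde p\|_{L^2}^2+\nu_s(\mathbb X)=\int(v^2q+\Pi)\,d\xi\le C\varepsilon^2. \tag{5.2}$$
Pushing $\psi_\xi=\mathcal S$ forward by $y$ gives the identity of measures
$$d\tilde\psi=(1+f)\,dx+\lambda,\qquad f=2\sigma\alpha(\tilde\psi)\tilde v+2\beta(\tilde\psi)\tilde p,\qquad \lambda=y_\#(\alpha\Pi\,d\xi)\ge0 .$$
By (5.2), $\|f\|_{L^2}^2+\lambda(\mathbb X)\le C\varepsilon^2$.

We apply the Calderón–Zygmund decomposition to $\lambda$. On $\mathbb R$, start from the intervals $(j\ell,(j+1)\ell]$, $j\in\mathbb Z$, with $\ell>\lambda(\mathbb R)$. On $\mathbb T_n$, start from $(0,nL]$, noting that $\lambda(\mathbb T_n)\le Cn\delta^2\le nL$ for small $\delta$. Bisect repeatedly, and stop at an interval $I$ as soon as $\lambda(I)>|I|$.

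The stopped intervals $I_j$ are disjoint and satisfy $|I_j|<\lambda(I_j)\le2|I_j|$. Their union $O$ has measure at most $\lambda(\mathbb X)$. Outside $O$, the measure $\lambda$ is absolutely continuous with density at most $1$.

Let $\lambda_*$ be this density outside $O$, and let $\lambda_*=\lambda(I_j)/|I_j|$ on $I_j$. Then $0\le\lambda_*\le2$, so $\|\lambda_*\|_{L^2}^2\le2\lambda(\mathbb X)$. Define
$$\gamma(x)=\tilde\psi(0)+\int_0^x(f+\lambda_*).$$
On $\mathbb T_n$ this function is periodic, because $\tilde\psi(nL)=\tilde\psi(0)+nL$. We have $\|\gamma'\|_{L^2}\le C\varepsilon$, and $x+\gamma(x)=\tilde\psi(x)$ outside $O$. Since $\phi$ and $\phi'$ are bounded,
$$\int_{\mathbb X}\rho[u(t),\gamma]\,dx\le C\big(\|\tilde v\|_{L^2}^2+\|\tilde p\|_{L^2}^2+\|\gamma'\|_{L^2}^2+|O|\big)\le C\varepsilon^2 .$$
Together with (5.2), this proves the theorem. ∎

## 6. Proof of Theorem 3

In this section $\|\cdot\|$ denotes the $L^2(\mathbb X)$ norm. The function $w(x,t)=u(x+ct,t)$ solves
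$$w_t=\mathcal N(w):=(c-w)w_x-G'*(w^2+\tfrac12w_x^2).$$
With $H=\phi^2+\frac12\phi'^2$, the profile equation $\mathcal N(\phi)=0$ reads $(c-\phi)\phi'=G'*H$.

**Lemma 9.** *If $d=\operatorname{dist}(u)\le1$, then:*

1. $\inf_{x_0}\|u-\phi(\cdot+x_0)\|_{H^1(I)}\le C(1+|I|)d$ *for every bounded interval $I\subset\mathbb X$;*
2. $\|\mathcal N(u)\|\le Cd$;
3. $\|u-\phi\|_{H^1}\le C(\|u-\phi\|+d)$.

*Proof.* It suffices to prove these bounds with $d^2$ replaced by $\int\rho[u,\gamma]\le4$, for an arbitrary such $\gamma$. Put $\theta=x+\gamma$. Then
$$\|u-\phi(\theta)\|_{H^1}+\|u-\phi(\theta)\|_\infty+\|u_x-\phi'(\theta)\|+\|\gamma'\|\le Cd .$$

For (1), take $x_0$ to be the mean of $\gamma$ over $I$ and apply Poincaré's inequality.

For (2), note that $(c-u)u_x$ differs from $((c-\phi)\phi')(\theta)=(G'*H)(\theta)$ by $O(d)$ in $L^2$. Also, $u^2+\frac12u_x^2-H(\theta)$ is the sum of a term that is $O(d)$ in $L^2$ and a term that is $O(d^2)$ in $L^1$. Convolution with $G'$ maps both spaces to $L^2$, uniformly in $\mathbb X$. Finally,
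$$\big|G'*(H\circ\theta)(x)-(G'*H)(\theta(x))\big|\le C\int_{\mathbb R} G(z)\,|\gamma(x-z)-\gamma(x)|\,dz ,$$
and the right side has $L^2$ norm at most $C\|\gamma'\|$.

For (3), put $l_0=\phi(\theta)-\phi$ and $l_1=\phi'(\theta)-\phi'$. Then $\|l_0\|\le\|u-\phi\|+Cd$ and $l_1=l_0'-\gamma'\phi'(\theta)$. By (1.2), $\phi''$ is a Lipschitz function of $\phi$, so $|l_1'|\le C(|l_0|+|\gamma'|)$. Therefore
$$\|l_1\|^2=\|l_1\|_{H^{-1}}^2+\|l_1'\|_{H^{-1}}^2\le C(\|l_0\|+d)^2,$$
and (3) follows. ∎

**Parts (a) and (b).** Decrease $\delta$ so that $\varepsilon\le\delta$ in Theorem 2 implies $\operatorname{dist}(u(t))\le1$. For such data, Lemma 9(2) gives
$$\|w(t)-w(t')\|\le C\varepsilon|t-t'|. \tag{6.1}$$
Part (b) now follows from Lemma 9(1) and (3). Lemma 9(1) also gives (a) when $\|u_0-\phi\|_{H^1}\le\delta$. For larger data, (3.5) gives
$$\|u(t)-\phi\|_{H^1}\le\|u_0-\phi\|_{H^1}+2\|\phi\|_{H^1(\mathbb T_n)}\le(1+C\sqrt n/\delta)\|u_0-\phi\|_{H^1}.$$

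**Part (c).** We have $\mathcal N(\phi+V)=AV+\mathcal N_2(V)$, where $\mathcal N_2$ is quadratic and
$$AV=((c-\phi)V)_x-G'*(2\phi V+\phi'V_x),\qquad \|\mathcal N_2(V)\|\le C\|V\|_{H^1}^2 .$$
Thus $A$ is $(c-\phi)\partial_x$ plus a bounded operator on $L^2$. Since $c-\phi>0$, it generates a strongly continuous group, has domain $H^1$, and has graph norm equivalent to the $H^1$ norm. For a fixed large $z$, the map $z-A:H^1\to L^2$ is an isomorphism. All these bounds are uniform in $\mathbb X$.

For real $\chi,f\in H^1(\mathbb X)$ and small $\tau>0$, let $w^\tau$ have data $\phi(x+\tau\chi)+\tau f$. Theorem 2 applies with $\gamma_0=\tau\chi$ and $\varepsilon\le\tau(\|\chi'\|+\|f\|_{H^1})$.

Put $V^\tau=(w^\tau-\phi)/\tau$. Then $V^\tau(0)\to\chi\phi'+f$ in $L^2$ as $\tau\to0$. By (6.1) and Lemma 9(3), on bounded time intervals $V^\tau$ is Lipschitz in $L^2$ and bounded in $H^1$, uniformly in $\tau$. Since $V^\tau_t=AV^\tau+\tau\mathcal N_2(V^\tau)$, Duhamel's formula gives
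$$V^\tau(t)\to e^{tA}(\chi\phi'+f)\quad\text{in }L^2. \tag{6.2}$$
Divide (6.1) by $\tau|t-t'|$, let $\tau\to0$, and then let $t'\to t$. This yields
$$\|Ae^{tA}(\chi\phi'+f)\|\le C(\|\chi'\|+\|f\|_{H^1})\qquad\text{for all }t. \tag{6.3}$$

Take $\chi=0$. Integrating in time and using the graph norm, we get $\|e^{tA}f\|_{H^1}\le C(1+|t|)\|f\|_{H^1}$. Conjugation by $z-A$ gives the same bound on $L^2$. The Laplace transforms of the group in positive and negative time then provide the resolvent at every point off $i\mathbb R$.

**Part (d).** The profile equation gives $A\phi=-c\phi'$. Hence, for smooth $\chi\in H^1(\mathbb X)$, we have $A(\chi\phi)=-c\chi\phi'+f_\chi$, with
$$f_\chi=(c-\phi)\phi\chi'-G'*(\phi\phi'\chi')-2\big[G'*(\chi H)-\chi\,G'*H\big].$$
As in Lemma 9(2), $\|f_\chi\|\le C\|\chi'\|$. By (6.3), $\|e^{tA}(\chi\phi')-\chi\phi'\|\le C|t|\,\|\chi'\|$. Insert these bounds and (c) in
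$$e^{tA}(\chi\phi)=\chi\phi+\int_0^te^{t'A}(-c\chi\phi'+f_\chi)\,dt' .$$
For $t\ge1$ we obtain
$$\|e^{tA}(\chi\phi)+ct\chi\phi'\|\le C\big(\|\chi\|+t^2\|\chi'\|\big). \tag{6.4}$$

*Growth in time.* Fix a large $t$. On a torus take $\chi=1$. On the line take $\chi=\chi_1(x/\ell)$, with $0\ne\chi_1\in C_c^\infty$ and $\ell$ sufficiently large. Then $\|\chi\phi'\|$, $\|\chi\phi\|_{H^1}$ and $\|\chi\|$ are comparable, and (6.4) gives
$$\|e^{tA}(\chi\phi)\|\ge C^{-1}t\,\|\chi\phi\|_{H^1}.$$
This proves that (c) is sharp. By (6.2), applied to the data $\phi+\tau\chi\phi$, so is the factor $1+|t|$ in (b).

*Growth in $n$.* On $\mathbb T_n$ with $n\ge3$, take $\chi=\cos(2\pi x/(nL))$. Then
$$\chi\phi'\perp\phi',\qquad \|\chi\phi'\|^2=\tfrac12\|\phi'\|^2,\qquad \|\chi'\|=\frac{2\pi}{nL}\|\chi\| .$$
By (6.4), the $L^2$ distance from $e^{tA}(\chi\phi)$ to the line $\mathbb R\phi'$ is at least
$$(C^{-1}t-C-Ct^2/n)\|\chi\| .$$
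Let $t$ be a small fixed multiple of $n$. For large $n$, this distance is at least $C^{-1}n\|\chi\phi\|_{H^1}$.

The translates of $\phi$ form a smooth embedded closed curve in $L^2(\mathbb T_n)$, with tangent $\phi'$ at $\phi$. So by (6.2), the solutions with data $u_0=\phi+\tau\chi\phi$ satisfy, at this time $t$,
$$\liminf_{\tau\downarrow0}\frac{\inf_{x_0}\|u(t)-\phi(\cdot+x_0)\|}{\|u_0-\phi\|_{H^1}}\ge C^{-1}n .$$
This proves that (a) is sharp. ∎
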